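\documentclass[letterpaper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Thompson's Group $V$ and the Approximation Property]{Thompson's Group $V$ Does Not Have the Approximation Property}
\author{Claude}
\date{Autonomous unpublished manuscript}


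\begin{abstract} Thompson's group $F$ was recently shown to be nonamenable, and then not weakly amenable. We prove that Thompson's group $V$ fails the approximation property of Haagerup and Kraus, which is much weaker than either condition. The proof shows that a certain positivity condition on representations survives every transfinite sequence of bounded limits of multipliers. As a consequence, the operator approximation property fails for the reduced $C^*$-algebra of $V$, and for the Toeplitz algebra of the right LCM semigroup obtained by adjoining permutations to Thompson's monoid.
\end{abstract}

\maketitle

\section{Introduction}

Positive definite kernels on a semigroup or a group serve two purposes. They produce dilations, and they approximate the identity map on the associated operator algebras. The first purpose is pursued by Li \cite{Li}, who characterizes the representations of a right LCM semigroup that have a Nica-covariant dilation and applies the result to Thompson's monoid $F^+$. The interest in that example comes from the second purpose, through the amenability problem for Thompson's group $F$. This problem has now been answered in the negative \cite{OpenAI}, and Fujiwara \cite{Fujiwara} has deduced that $F$ is not even weakly amenable. One would like to know whether any form of Fej\'er summation remains available on Thompson's groups.

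The weakest form in common use is the approximation property (AP) of Haagerup and Kraus \cite{HK}. It places no bound on the norms of the approximating kernels, and it is stable under extensions and increasing unions. In particular, the wreath products that obstruct weak amenability do not obstruct the AP. The known groups without the AP come from non-exact groups, or from higher rank rigidity: lattices in higher rank groups \cite{LdlS,HdL} and on $\widetilde A_2$-buildings \cite{LSW}. Thompson's groups have the Haagerup property \cite{Farley}, so they contain no infinite group with property (T).

We prove that Thompson's group $V$ does not have the AP (Theorem \ref{thm.main}). Osajda \cite{Osajda} constructed infinitely presented groups that have the Haagerup property and are not exact. We know of no earlier finitely presented group that has the Haagerup property and fails the AP. The proof makes essential use of permutations, so it does not apply to $F$ or $T$, and it does not decide whether $V$ is exact.

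Several ingredients have precedents. Ozawa and Popa \cite{OP,Ozawa} showed that multipliers of nearly optimal norm are almost invariant under conjugation, and exploited this on an amenable normal subgroup. The first step of our induction is an instance of their argument. The use of commuting subgroups to control norms goes back to Cowling and Haagerup \cite{CH}, and the transfinite iteration of sequential closures to Banach. Averaged transpositions are a standard tool for the infinite symmetric group \cite{Okounkov}. The operators in Section \ref{sec.gapped} are modelled on Jones' representations of Thompson's groups \cite{Jones,BJ}, and the estimate there is in the spirit of mean field theory \cite{Pickl}.

Section \ref{sec.background} recalls multipliers and the group $V$. We filter the weak$^*$ closure of the finitely supported functions by countable ordinals, and attach a set of states to each level.

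In Section \ref{sec.gapped}, we introduce gapped representations. These are defined by a sequence of operator inequalities that the trivial representation violates. A representation that is not gapped turns out to weakly contain a special vector, fixed by an infinite symmetric group.

In Section \ref{sec.descent}, we show that an almost invariant state of a given level is mostly gapped on a smaller copy of $V$, provided all states of lower level are gapped. Section \ref{sec.main} moves the special vector into that smaller copy with no loss in the constants, which closes the induction. The consequences for operator algebras and right LCM semigroups are collected in Section \ref{sec.app}.

\section{Background}\label{sec.background}

\subsection{Multipliers}

Let $G$ be a countable group. Functions on $G$ are extended linearly to $\CC G$, and a \emph{state} is a positive definite function with value $1$ at $e$. A function $\psi$ is a \emph{multiplier} if the kernel $\psi(s^{-1}t)$ is a Schur multiplier on $\mathcal{B}(\ell^2G)$. We write $\|\psi\|$ for its Schur norm, and use two standard descriptions of it (see \cite[Appendix D]{BO}).

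First, $\|\psi\|\leq K$ if and only if $\psi(s^{-1}t)=\ip{u(t)}{v(s)}$ for Hilbert space valued functions $u,v$ bounded by $\sqrt K$. Second, $\|\psi\|$ is the supremum of $|\psi(q)|$ over all \emph{tests}
$$q=\sum_{i,j=1}^n \overline{\alpha_i}\,T_{ij}\,\alpha'_j\;h_i^{-1}h_j\in\CC G.$$
Here $h_1,\dots,h_n\in G$ need not be distinct, $\alpha,\alpha'\in\CC^n$ are unit vectors, and $T$ is a contraction. Direct sums show that the tests form a balanced convex set.

We call a test \emph{symmetric} if $\alpha=\alpha'$ and $T$ is a self-adjoint unitary. If $q$ is a test, then $(q+q^*)/2$ is a symmetric test. Indeed, use the matrix $\left[\begin{smallmatrix}0&T\\T^*&0\end{smallmatrix}\right]$ and the vector $(\alpha,\alpha')/\sqrt2$, then dilate the matrix to a self-adjoint unitary and pad the vector with zeros.

The multipliers form a dual Banach space, and on bounded sets the weak$^*$ topology is that of pointwise convergence. The group $G$ has the \emph{AP} if the constant function $1$ lies in the weak$^*$ closure of the finitely supported functions \cite{HK}.

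\begin{definition} Let $\cM_0(G)$ be the space of finitely supported functions. Let $\cM_{\beta+1}(G)$ consist of the pointwise limits of norm bounded sequences in $\cM_\beta(G)$, and take unions at limit ordinals.

A sequence of multipliers is \emph{almost positive} if $\|\psi_n\|\to1$ and $\psi_n(e)\to1$. Let $\Sigma_\beta(G)$ be the set of pointwise limits of almost positive sequences in $\cM_\beta(G)$.
\end{definition}

The $\cM_\beta(G)$ form an increasing family of linear spaces. By induction, each is stable under $\psi\mapsto\psi^*$, where $\psi^*(g)=\overline{\psi(g^{-1})}$. Likewise, if $j:H\to G$ is an embedding and $g,g'\in G$, then $\psi\mapsto\psi(g\,j(\cdot)\,g')$ maps $\cM_\beta(G)$ contractively into $\cM_\beta(H)$.

\begin{lemma}\label{lm.AP} If $G$ has the AP, then $1\in\Sigma_\beta(G)$ for some countable ordinal $\beta$.
\end{lemma}

\begin{proof} The union of the $\cM_\beta(G)$ over countable $\beta$ is closed under pointwise limits of bounded sequences. The unit ball is weak$^*$ metrizable, so this union is weak$^*$ closed by the Krein--\v{S}mulian theorem. Hence $1\in\cM_\beta(G)$ for some $\beta$, and the constant sequence is almost positive.
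\end{proof}

\begin{lemma}\label{lm.states} Let $\varphi$ be the pointwise limit of an almost positive sequence $\psi_n$. Then $\varphi$ is a state. If $(\pi,\xi)$ is its GNS representation, then:
\begin{enumerate}
\item $\limsup\|\psi_n(g\cdot g)-\psi_n\|\leq2\|\pi(g)\xi-\xi\|$ for every involution $g$;
\item if $\varphi\in\Sigma_\beta(G)$, then every pointwise limit of vector states of $\pi$ is in $\Sigma_\beta(G)$.
\end{enumerate}
\end{lemma}

\begin{proof} Factor $\psi_n$ through $u_n,v_n$ bounded by $\|\psi_n\|^{1/2}$. Then $\|u_n(s)-v_n(s)\|\to0$ uniformly in $s$. For $b=\sum b_hh\in\CC G$, put $u_n^b(s)=\sum b_hu_n(sh)$, and define $v_n^b$ likewise. We have
$$\psi_n(b^*s^{-1}tc)=\ip{u_n^c(t)}{v_n^b(s)},$$
so $\|u_n^b(s)\|^2$ and $\|v_n^b(s)\|^2$ tend to $\varphi(b^*b)$ uniformly in $s$. Thus $\varphi$ is a state and
$$\limsup\|\psi_n(b^*\cdot c)\|\leq\|\pi(b)\xi\|\,\|\pi(c)\xi\|.$$
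The pairs $(b,c)=(g-1,g)$ and $(1,g-1)$ give (1). Taking $b=c$ gives (2), since $\Sigma_\beta(G)$ is pointwise closed by a diagonal argument.
\end{proof}

\begin{lemma}\label{lm.witness} Let $\cM$ be $\cM_\beta(G)$ or the space of all multipliers. Suppose $a=a^*\in\CC G$ satisfies $\varphi(a)<0$ for every limit $\varphi$ of an almost positive sequence in $\cM$. Then there is $t\in(0,1]$ with $|\chi(1+ta)|\leq\|\chi\|$ for all $\chi\in\cM$.
\end{lemma}

\begin{proof} Otherwise there are $t_n\downarrow0$ and $\chi_n\in\cM$ of norm one with $\chi_n(1+t_na)>1$. Since $|\chi_n(e)|\leq1$, we get $\re\chi_n(a)>0$ and $\chi_n(e)\to1$. A pointwise limit of a subsequence has $\varphi(a)\geq0$, a contradiction.
\end{proof}

\subsection{Thompson's group $V$}

Let $\fC=\{0,1\}^{\mathbb N}$. A \emph{chart} is an injective map $x:\fC\to\fC$ for which there are words $u_1,\dots,u_n,v_1,\dots,v_n$ such that the cylinders $u_i\fC$ partition $\fC$ and $x(u_i\omega)=v_i\omega$ for all $\omega\in\fC$. The bijective charts form the group $V$ \cite{CFP}. Every nonempty clopen set is the range of a chart. When we speak of disjoint charts, or of unions of charts, we refer to their ranges.

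For a word $w$, let $xw$ be the chart $\omega\mapsto x(w\omega)$. Thus $x0$ and $x1$ are the two halves of $x$. For $h\in V$, let $h_x$ be $xhx^{-1}$ extended by the identity; this notation extends linearly to $\CC V$. Disjoint charts $x,y$ define the \emph{transposition} $(x\ y)\in V$, which exchanges $x(\omega)$ and $y(\omega)$. Notice that
$$g(x\ y)g^{-1}=(gx\ gy),\qquad (x\ y)=(x0\ y0)(x1\ y1).$$
The transpositions within a set $Y$ of disjoint charts generate a copy $S_Y\subset V$ of the finitary symmetric group. A vector in a unitary representation is \emph{symmetric in $Y$} if it is fixed by $S_Y$.

For a nonempty clopen set $\Omega$, let $V_\Omega\cong V$ be the subgroup supported in $\Omega$. A \emph{$k$-frame} in $\Omega$ is a list of $k$ disjoint charts whose union is a proper subset of $\Omega$. The group $V_\Omega$ acts transitively on the $k$-frames in $\Omega$.

\section{Gapped Representations}\label{sec.gapped}

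All representations are unitary, and we usually omit them from the notation. For disjoint charts $x,y,y'$, define self-adjoint elements of $\CC V$ by
\begin{align*}
s_x&=\tfrac12\big(1+(x0\ x1)\big),\\
\ell(x,y,y')&=(x0\ y)(x1\ y'),\\
\nu(x,y,y')&=s_x\big(1-(x0\ y')\big)(x1\ y)\,s_x.
\end{align*}

\begin{definition} Let $\pi$ be a representation of $V_\Omega$, and let $x_1,\dots,x_k$ be a frame in $\Omega$ with $k\geq3$. Write $\ell,\nu$ for the elements attached to $x_1,x_2,x_3$, and put
$$D_k=1-\ell+k^{1/4}\nu.$$
Let $E_k=E_k(\pi)$ be the infimum of $\ip{D_k\xi}{\xi}$ over unit vectors $\xi$ symmetric in the frame. It does not depend on the frame.
\end{definition}

\begin{remark} The following picture motivates the definition and is not used in the proofs. In Jones' representations, each chart carries a Hilbert space $\mathcal K$, and an isometry $\mathcal K\to\mathcal K\otimes\mathcal K$ describes the passage to its halves. Suppose every chart of the frame carries the same vector $v$. Then $\ell$ measures the probability that both halves of a chart again carry $v$, and $\nu$ measures the event that exactly one does.
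\end{remark}

\subsection{Averaged transpositions}

Let $Y$ be a set of $n$ disjoint charts, and let $\cH^Y$ be the space of vectors symmetric in $Y$. For a chart $z$ disjoint from $Y$, put
$$p_z=\frac1{n+1}\Big(1+\sum_{y\in Y}(z\ y)\Big).$$
Adding a chart to $Y$, or removing one, changes $p_z$ by $O(1/n)$ in norm. We write $\approx$ for equality up to $O(1/n)$, on vectors of norm at most one. All implied constants are absolute.

\begin{lemma}\label{lm.calculus} The following hold on $\cH^Y$.
\begin{enumerate}
\item $p_z$ is the projection onto the vectors symmetric in $Y\cup\{z\}$. If $g$ is supported off $Y$, then $gp_zg^{-1}=p_{gz}$.
\item If $z,z'$ are disjoint, then $p_zp_{z'}$ is within $O(1/n)$ of the projection onto the vectors symmetric in $Y\cup\{z,z'\}$.
\item Let $y$ be a further chart, disjoint from $z$ and $Y$. Let $B,B'$ be products of boundedly many group elements supported off $Y\cup\{y\}$ and operators $p_{z'}$ with $z'$ disjoint from $y$. If $\eta,\eta'$ are symmetric in $Y\cup\{y\}$, then
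$$\ip{B(z\ y)B'\eta}{\eta'}\approx\ip{Bp_zB'\eta}{\eta'}.$$
\end{enumerate}
\end{lemma}

\begin{proof} The identity and the transpositions $(z\ y)$ represent the cosets of $S_Y$ in $S_{Y\cup\{z\}}$, which gives (1). Applying this twice gives (2). For (3), conjugate by $(y\ y_1)$ with $y_1\in Y$. This fixes $\eta,\eta'$ and changes $B,B'$ by $O(1/n)$. Now average over $y_1$.
\end{proof}

In particular, $p_zp_{z'}\approx p_{z'}p_z\approx(z\ z')p_zp_{z'}$ for disjoint $z,z'$. Define
$$L_x=p_{x0}p_{x1},\qquad U_x=(1-p_{x0})p_{x1}s_x .$$
Up to $O(1/n)$, the operator $L_x$ is a projection with $s_xL_x\approx L_x\approx L_xs_x$, and operators attached to disjoint charts commute. The flip $(x0\ x1)$ exchanges the nearly orthogonal projections $(1-p_{x0})p_{x1}$ and $(1-p_{x1})p_{x0}$, and it fixes the range of $s_x$. Hence
\begin{equation}\label{eq.half}
\|U_x\eta\|^2\leq\tfrac12\|\eta\|^2+O(1/n).
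\end{equation}

By Lemma \ref{lm.calculus}(3), between vectors symmetric in $Y\cup\{y,y'\}$ we may replace $\ell(x,y,y')$ by $L_x$, and $\nu(x,y,y')$ by $U_x^*U_x$. Thus $\ip{\nu\xi}{\xi}\geq-O(1/k)$ when $\xi$ is symmetric in a $k$-frame. Since $1-\ell\geq0$, it follows that
\begin{equation}\label{eq.mono}
E_k\geq-O(k^{-3/4}),\qquad E_j\leq E_k+O(k^{-3/4})\quad(3\leq j\leq k).
\end{equation}

\subsection{Enlarging a frame}

The next result says that a small value of $E_k$ controls all later values, uniformly over representations.

\begin{proposition}\label{pn.growth} There is an absolute constant $C_0$ such that, whenever $E_k+C_0k^{-1/4}\leq1/100$, we have
$$\limsup_{m\to\infty}E_m\leq E_k+C_0k^{-1/4}.$$
\end{proposition}

\begin{proof} The main point is that, for large $k$ with $E_k\leq1/100$,
\begin{equation}\label{eq.rec}
E_{k+1}-E_k\leq\tfrac19\max(E_k-E_{k-1},0)+O(k^{-5/4}).
\end{equation}
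Granting this, take $C_0$ so large that the hypothesis forces $k$ to be large. By \eqref{eq.mono}, some $j\in(k/2,k]$ has $E_j-E_{j-1}=O(1/k)$ or $E_j\leq E_{j-1}$, and $E_j\leq E_k+O(k^{-3/4})$. Summing \eqref{eq.rec} from $j$ onward gives $E_m\leq E_k+O(k^{-1/4})$ for all $m\geq j$. For large $C_0$, this bound keeps $E_m\leq1/100$ throughout, and the proposition follows.

We now prove \eqref{eq.rec}. Fix a frame $x_1,\dots,x_k$. A bar denotes the average of $\ell$, $\nu$ or $D_k$ over all placements of its three arguments in the frame. On symmetric vectors, $\overline{D_k}$ acts as the compression of $D_k$. Hence there is a symmetric unit vector $\xi$ with $\|\overline{D_k}\xi-E_k\xi\|\leq k^{-2}$. Put
$$x=x_1,\quad x'=x_4,\quad z=x_k,\quad w=z0,\quad Y=\{x_7,\dots,x_{k-1}\},$$
$$\zeta=U_z\xi,\qquad r=\|\zeta\|^2,\qquad r'=\|(1-L_x)\zeta\|^2.$$

\textbf{Step 1: $r'$ is small relative to $r$.} We have $\ip{\overline{D_k}\xi}{\bar\nu\xi}\approx E_kr$. The left side equals $\ip{(1-\bar\ell)\xi}{\bar\nu\xi}+k^{1/4}\|\bar\nu\xi\|^2$. All but a fraction $O(1/k)$ of the pairs of placements are disjoint, so the first term is $\approx r'$. Therefore
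\begin{equation}\label{eq.rr}
r'\leq r/100+O(1/k).
\end{equation}

\textbf{Step 2: splitting a chart.} Let $\xi_+$ be the symmetrization of $\xi$ over the $(k+1)$-frame $x_1,\dots,x_{k-1},z0,z1$, and let $\xi_-=\xi-\xi_+$. Both vectors are symmetric in $x_1,\dots,x_{k-1}$, and $\xi_+\approx L_z\xi$. For $Q\in\{\ell,\nu\}$, placed on $x_1,x_2,x_3$, put
$$\Delta(Q)=\ip{Q\xi_+}{\xi_+}+\ip{Q\xi_-}{\xi_-}-\ip{Q\xi}{\xi}=-2\re\ip{Q\xi_+}{\xi_-}.$$

The sum of all placements of $Q$ in the new frame commutes with its symmetrizer, so its coefficient between $\xi_+$ and $\xi_-$ vanishes. The $(k-1)(k-2)(k-3)$ placements avoiding $z0,z1$ each contribute $\ip{Q\xi_+}{\xi_-}$. Only $O(k)$ placements use both halves.

Let $Q_i$ be $Q$ with its $i$-th argument replaced by $w$. Since the flip $(z0\ z1)$ fixes $\xi_+$, the placements using exactly one half contribute
$$2(k-1)(k-2)\sum_{i=1}^3\ip{Q_i\xi_+}{s_z\xi_-}.$$
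Moreover, $Q_i\xi_+$ is in the range of $p_{z1}$, and $p_{z1}s_z\xi_-\approx\zeta$. We conclude that
\begin{equation}\label{eq.drift}
\Delta(Q)=\frac4k\re\sum_{i=1}^3\ip{Q_i\xi_+}{\zeta}+O(k^{-2}).
\end{equation}
In particular, $|\Delta(\ell)|\leq12\sqrt r/k+O(k^{-2})$.

\textbf{Step 3: the three terms for $\nu$.} We repeatedly use $p_w\xi_+=\xi_+$ and $p_w\zeta\approx0$. By symmetry,
\begin{equation}\label{eq.Uplus}
\|U_w\xi_+\|=\|U_x\xi_+\|\approx\|L_zU_x\xi\|\leq\|U_x\xi\|=\sqrt r.
\end{equation}
The first term is $\ip{\nu_1\xi_+}{\zeta}\approx\ip{U_w\xi_+}{U_w\zeta}$. By \eqref{eq.half} and \eqref{eq.Uplus}, its modulus is at most $r/\sqrt2+O(k^{-1/2})$.

For the second term, put $B_x=(1-p_{x0})(1-p_{x1})s_x$ and $\theta=(x1\ w)B_x\xi_+$. The transposition $(x1\ w)$ exchanges $p_{x1}$ and $p_w$, and $p_x\zeta\approx\zeta$. Thus
$$\ip{\nu_2\xi_+}{\zeta}\approx\ip{(x1\ w)(1-p_{x0})s_x\xi_+}{s_x\zeta}\approx\ip{\theta}{U_x\zeta}\approx\ip{p_xU_x^*\theta}{\zeta}.$$
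By Lemma \ref{lm.calculus}(3),
\begin{align*}
\|p_xU_x^*\theta\|^2&\approx\ip{(x\ x')U_x^*\theta}{U_x^*\theta}=\ip{U_xU_{x'}^*(x\ x')\theta}{\theta}\\
&\approx\ip{U_{x'}^*U_x(x\ x')\theta}{\theta}=\ip{(x\ x')U_{x'}\theta}{U_{x'}\theta}\leq\|U_{x'}\theta\|^2.
\end{align*}
Also $\|U_{x'}\theta\|\approx\|L_zB_xU_{x'}\xi\|\leq\|B_x\zeta\|$. Since $B_xL_x\approx0$, this is at most $\sqrt{r'}+O(1/k)$. Hence the second term has modulus at most $\sqrt{rr'}+O(k^{-1/2})$.

In the third term, the summand $s_x(x1\ x_2)s_x$ of $\nu_3$ commutes with $p_w$, so it contributes $O(1/k)$. What remains is
$$\ip{\nu_3\xi_+}{\zeta}\approx-\ip{(x0\ w)p_{x1}s_x\xi_+}{s_x\zeta}\approx-\ip{(x0\ w)U_xL_z\xi}{L_x\zeta}.$$
Now $(x\ z)=(x0\ w)(x1\ z1)$ fixes $\xi$, so
$$(x0\ w)U_xL_z\xi=(x1\ z1)U_zL_x\xi\approx U_zL_x\xi\approx L_x\zeta.$$
The middle step holds because $U_zL_x\xi$ is nearly fixed by $p_{x1}p_{z1}$. Thus the third term is $\approx-\|L_x\zeta\|^2\approx-(r-r')$.

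Since $1/\sqrt2+1/10+1/100-1<-0.18$, equations \eqref{eq.rr} and \eqref{eq.drift} give
$$\Delta(\nu)\leq-0.7\,r/k+O(k^{-3/2}).$$

\textbf{Step 4: conclusion.} Let $c=\|\xi_+\|^2\approx\ip{\ell\xi}{\xi}$. Then $c\geq1-E_k-O(k^{-3/4})\geq0.9$. We have $\ip{\nu\xi_+}{\xi_+}\leq r+O(1/k)$ by \eqref{eq.Uplus}, and $\ip{\nu\xi_-}{\xi_-}\geq-O(1/k)$. Therefore
\begin{align*}
cE_{k+1}+(1-c)E_{k-1}&\leq\ip{D_{k+1}\xi_+}{\xi_+}+\ip{D_{k-1}\xi_-}{\xi_-}\\
&\leq E_k-\Delta(\ell)+k^{1/4}\Delta(\nu)+\tfrac14k^{-3/4}r+O(k^{-7/4})\\
&\leq E_k+\frac{12\sqrt r-0.45\,k^{1/4}r}{k}+O(k^{-5/4}).
\end{align*}
The numerator is at most $80k^{-1/4}$ for every $r\geq0$, and \eqref{eq.rec} follows.
\end{proof}

\begin{definition} Put $t_0=10^{-20}$. A representation of $V_\Omega$ is \emph{gapped} if
$$E_k\geq t_0-C_0k^{-1/4}\quad\text{for all }k\geq3.$$
Given a representation of $V$, let $P_\Omega$ be the projection onto the largest gapped subrepresentation of its restriction to $V_\Omega$.
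\end{definition}

Each of these conditions says that a fixed element of $\CC V_\Omega$ is represented by a positive operator. Being gapped is therefore preserved by direct sums and weak containment. It follows that $P_\Omega$ exists and is central in the von Neumann algebra generated by $V_\Omega$. If $\Omega'\subseteq\Omega$, then $P_\Omega\leq P_{\Omega'}$. The trivial representation has $E_k=0$ for all $k$, so it is not gapped.

\begin{corollary}\label{cor.special} Let $x_i$ be the chart $\omega\mapsto0^{i-1}1\omega$. If a representation $\pi$ of $V$ is not gapped, then some pointwise limit $\varphi$ of its vector states satisfies
$$\varphi(\ell)>1-t_0,\qquad\varphi(\nu)=0,\qquad\varphi\big((x_i\ x_j)\big)=1\quad(i\neq j).$$
\end{corollary}

\begin{proof} By Proposition \ref{pn.growth}, there is $t<t_0$ such that, for all large $m$, some unit vector $\xi_m$ symmetric in $x_1,\dots,x_m$ has $\ip{D_m\xi_m}{\xi_m}\leq t$. Recall that $1-\ell\geq0$ and $\ip{\nu\xi_m}{\xi_m}\geq-O(1/m)$. Hence any limit point of these vector states will do.
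\end{proof}

\section{Descent to a Lower Level}\label{sec.descent}

Fix disjoint charts $x_1,x_2,o$. Define a set of pairwise disjoint charts by
$$X=\{o\}\cup X_1\cup X_2,\qquad X_i=\{x_iw1: w\in\{00,01\}^*\},$$
where $\{00,01\}^*$ is the free monoid on these two words. Put
$$g_1=(x_100\ \ x_2),\quad g_2=(x_101\ \ x_2),\quad g_3=(x_1\ x_2),\quad g_4=(o\ \ x_11).$$
The elements $g_1,g_2,g_3$ permute $X$ and fix $o$, so they normalize $S_X$. The element $g_4$ belongs to $S_X$. Let $\Phi$ be the canonical conditional expectation of $C^*(S_X)$ onto $C^*(S_{X\setminus\{o\}})$, which kills the permutations that move $o$.

\subsection{Almost invariant states of the symmetric group}

We use the following facts about the standard form $L^2(M)$ of a von Neumann algebra \cite[Chapter IX]{Takesaki}. Each normal positive functional $f$ is represented, for both the left and the right action, by a canonical vector $f^{1/2}$. One has $\|f^{1/2}-f'^{1/2}\|^2\leq\|f-f'\|$, and the closure of $Mf^{1/2}$ is $L^2(M)\operatorname{supp}(f)$. Each automorphism $\vartheta$ is implemented by the unitary $af^{1/2}\mapsto\vartheta(a)(f\circ\vartheta^{-1})^{1/2}$.

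Finally, a faithful normal conditional expectation $\Psi:M\to N$ gives an isometric inclusion $L^2(N)\subseteq L^2(M)$ with $f^{1/2}=(f\circ\Psi)^{1/2}$, and the compression of $a\in M$ to $L^2(N)$ is $\Psi(a)$ (see \cite{Takesaki,Kosaki}).

\begin{proposition}\label{pn.filter} Let $\rho$ be a state of $C^*(S_X)$ and let $\delta>0$. Suppose $\|\rho\circ\Ad g_i-\rho\|\leq2\delta$ for $i=1,2,3$, and $1-\rho(g_4)\leq\delta$. Then for every $\varepsilon>0$ there is $R\in\CC S_X$ with
$$0\leq R\leq1,\qquad\|\Phi(R)\|\leq\varepsilon,\qquad\rho(1-R)\leq34\sqrt\delta.$$
\end{proposition}

\begin{proof} Let $M=C^*(S_X)^{**}$ and $N=C^*(S_{X\setminus\{o\}})^{**}$, and extend $\Phi$ normally. Let $s$ be the supremum of the supports of the functionals $f\circ\Phi$, for $f\in N_*^+$. Then $s$ commutes with $N$ and $\Phi(1-s)=0$. The map $a\mapsto\Phi(a)s$ is a faithful conditional expectation of $sMs$ onto $Ns\cong N$. Applying the last fact above in $L^2(sMs)=sL^2(M)s$, we get
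$$\ip{\sigma(f\circ\Phi)^{1/2}}{(f'\circ\Phi)^{1/2}}=0\quad\text{whenever }\sigma\in S_X\text{ moves }o.$$
Consequently, the spaces
$$\mathcal K_y=\overline{\operatorname{span}}\{\sigma(f\circ\Phi)^{1/2}:\sigma o=y,\ f\in N_*^+\},\qquad y\in X,$$
are mutually orthogonal. Their sum is $L^2(M)s$.

Let $m(y)$ be the squared norm of the component of $\rho^{1/2}$ in $\mathcal K_y$. This defines a measure on $X$ of total mass $\rho(s)$. For $i\leq3$, the unitary implementing $\Ad g_i$ maps $\mathcal K_y$ onto $\mathcal K_{g_iy}$. For $i=4$, left multiplication by $g_4$ does so. Each of these unitaries moves $\rho^{1/2}$ by at most $\sqrt{2\delta}$. Hence
$$|m(g_iA)-m(A)|\leq\delta':=2\sqrt{2\delta}\qquad(A\subseteq X).$$

The sets $g_1X_2$ and $g_2X_2$ are disjoint subsets of $X_1=g_3X_2$. Thus
$$2m(X_2)-2\delta'\leq m(X_1)\leq m(X_2)+\delta'.$$
This gives $m(X_2)\leq3\delta'$ and $m(X_1)\leq4\delta'$. Since $g_4o\in X_1$, we also get $m(o)\leq5\delta'$. Therefore $\rho(s)\leq12\delta'<34\sqrt\delta$.

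By Kaplansky's theorem, $1-s$ is a weak$^*$ limit of positive contractions $R_\alpha\in\CC S_X$. Then $\Phi(R_\alpha)\to0$ weakly and $\rho(1-R_\alpha)\to\rho(s)$. By Mazur's theorem, a suitable convex combination has the required properties.
\end{proof}

\subsection{Transfer to a finite group}

Let $Z\subset X$ be a finite set containing $o$. Let $\fB_Z$ be the group $C^*$-algebra of the finite group $\mathbb Z_2\wr S_Z$. We write $\tau$ for the generator of $\mathbb Z_2$, and $d_y$ for the copy of $d\in\CC\mathbb Z_2$ at $y\in Z$. Given $b\in\CC V$ and a function $\chi$ on $V$, define a linear functional $\chi_b$ on $\fB_Z$ by
$$\chi_b\Big(\big(\prod_{y\in A}\tau_y\big)\sigma\Big)=\chi\Big(\big(\prod_{y\in A}b_y\big)\sigma\Big),\qquad A\subseteq Z,\ \sigma\in S_Z.$$

\begin{lemma}\label{lm.transfer} Let $\cM$ be $\cM_\gamma(V)$ or the space of all multipliers. Suppose $b=b^*$ and $|\chi(b)|\leq\|\chi\|$ for all $\chi\in\cM$. Then $\|\chi_b\|\leq\|\chi\|$ for all $\chi\in\cM$.
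\end{lemma}

\begin{proof} Fix $\chi\in\cM$ and a contraction $W=\sum c_{A,\sigma}(\prod_{y\in A}\tau_y)\sigma$ in $\fB_Z$. For a family $(q^y)_{y\in Z}$ in $\CC V$, put
$$q=\frac1{|S_Z|}\sum_{s\in S_Z}\sum_{A,\sigma}c_{A,\sigma}\Big(\prod_{y\in A}(q^{s(y)})_y\Big)\sigma.$$
When every $q^y$ equals $b$, we have $\chi(q)=\chi_b(W)$.

As a function of a single $q^y$, the number $\chi(q)$ is a constant plus $\chi'(q^y)$ for some $\chi'\in\cM$. By the Hahn--Banach theorem, $b$ can be approximated by tests on the span of $\chi'$ and $\chi'^*$. Since $b=b^*$, the tests may be taken symmetric. Replacing the copies of $b$ one at a time, we see that it suffices to prove $|\chi(q)|\leq\|\chi\|$ when each $q^y$ is a symmetric test, with data $(h^y_i)$, $\alpha^y$, $T^y$ on $\CC^{n_y}$.

Represent $\fB_Z$ on $\ell^2(S_Z)\otimes\bigotimes_y\CC^{n_y}$ as follows. The permutation $\sigma$ acts on the first factor by the matrix with entries $1$ at the places $(s,s\sigma)$. On the block indexed by $s$, the element $\tau_y$ acts by $T^{s(y)}$ on the factor $s(y)$. This is a $*$-representation, so $W$ becomes a contraction $T$. To the basis vector indexed by $(s,(i_y))$, assign the group element $\big(\prod_y(h^y_{i_y})_y\big)s$. Put $\alpha=|S_Z|^{-1/2}\sum_se_s\otimes\bigotimes_y\alpha^y$. The test with these group elements, matrix $T$ and vectors $\alpha,\alpha$ is exactly $q$.
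\end{proof}

Taking $b=0$ shows that every multiplier $\psi$ restricts to a functional on $C^*(S_X)$ of norm at most $\|\psi\|$. Write $\kappa(\psi)=\|\psi\|-\re\psi(e)$.

\begin{lemma}\label{lm.positive} If $c\in\CC V$ is positive and invertible in $C^*(V)$, there is a constant $C$ such that
$$\re\psi(R^*c_oR)\geq-C\kappa(\psi)$$
for all multipliers $\psi$ and all contractions $R\in\CC S_X$.
\end{lemma}

\begin{proof} By Lemma \ref{lm.witness}, there is $t>0$ such that Lemma \ref{lm.transfer} applies to $b=1-tc$ and all multipliers. The element $W=R^*(1-\tau_o)R$ satisfies $\|W-1\|\leq1$. Hence
$$t\re\psi(R^*c_oR)=\re\psi_b(W)\geq\re\psi(e)-\|\psi\|.\qedhere$$
\end{proof}

The next lemma is the only place where we use that a multiplier is a bounded limit from a lower level. Its conclusion does not depend on the size of that bound.

\begin{lemma}\label{lm.moments} Let $a=a^*\in\CC V$ have $\ell^1$-norm at most $1$. Suppose that, for some $t\in(0,1]$, we have $|\chi(1+ta)|\leq\|\chi\|$ for all $\chi\in\cM_\gamma(V)$. Let $\psi\in\cM_{\gamma+1}(V)$, and let $R_n\in\CC S_X$ satisfy $0\leq R_n\leq1$ and $\|\Phi(R_n)\|\to0$. Then
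$$\limsup_{n\to\infty}\re\psi(R_na_oR_n)\leq\kappa(\psi).$$
\end{lemma}

\begin{proof} Write $\psi$ as a pointwise limit of elements of $\cM_\gamma(V)$ of norm at most $K$. By Lemma \ref{lm.transfer}, on every $\fB_Z$ we have
$$\|\psi_{1+ta}\|\leq K,\qquad\|\psi_a\|\leq\|\psi\|.$$

Let $R=R_n\in\CC S_Z$ and $d\in\CC\mathbb Z_2$. Expand each $R$ in $(Rd_oR)^j$, and move the permutations to the right. This gives a combination of words $d_{y_1}\cdots d_{y_j}\sigma$. Let $W_j(d)$ be the sum of the terms in which $y_1,\dots,y_j$ are distinct. We claim that
\begin{equation}\label{eq.collision}
\|(Rd_oR)^j-W_j(d)\|\leq j\,(j\|d\|)^j\,\|\Phi(R)\|^{1/2}.
\end{equation}

To see this, take the representation in the proof of Lemma \ref{lm.transfer} with every $T^y=\operatorname{diag}(1,-1)$. It is equivalent to the regular representation, hence faithful. There $d_o$ becomes $D=\sum_y\Pi_y\otimes d^{(y)}$. Here $\Pi_y$ projects onto the span of $\{e_s:s(o)=y\}$, and $d^{(y)}$ is $d$ acting on the factor $y$. Notice that
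$$\|R\Pi_y\|^2\leq\|\Pi_yR\Pi_y\|\leq\|\Phi(R)\|.$$

Colour the points of $Z$ independently and uniformly with $j$ colours. Let $D_i$ be $j$ times the sum of $\Pi_y\otimes d^{(y)}$ over the points of colour $i$. No point has two colours, so $W_j(d)$ is the expectation of $RD_1R^2D_2\cdots R^2D_jR$. The coefficients of $D_i-D$ are independent, centred, and bounded by $j$. Therefore, for each fixed vector $v$,
$$\mathbb E\|R(D_i-D)v\|^2\leq j^2\|d\|^2\|\Phi(R)\|\,\|v\|^2.$$
Replace $D_j,D_{j-1},\dots,D_1$ by $D$ in this order, so that all factors to the right of the one being replaced are deterministic. This proves \eqref{eq.collision}.

The words in $W_j$ involve distinct charts, so
$$\psi_{1+ta}\big(W_j(\tau-1)\big)=t^j\,\psi_a\big(W_j(\tau)\big).$$
By \eqref{eq.collision} and the binomial theorem, for each fixed $m$ and as $n\to\infty$,
$$\psi_a\big((1+tR\tau_oR)^m\big)=\psi_{1+ta}\big((1+R(\tau_o-1)R)^m\big)+o(1).$$
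The element $1+R(\tau_o-1)R$ is a contraction, so the right side is bounded by $K+o(1)$.

Let $\mu_n$ be the complex measure on $[-1,1]$ given by $f\mapsto\psi_a(f(R_n\tau_oR_n))$. It has norm at most $\|\psi\|$, total mass $\psi(e)$, and first moment $\psi(R_na_oR_n)$. Every weak$^*$ limit point $\mu$ satisfies $|\int(1+tu)^m\,d\mu(u)|\leq K$ for all $m$. Thus the Cauchy transform of the image of $\mu$ under $u\mapsto1+tu$ extends analytically to the exterior of the closed unit disc. By Stieltjes inversion, $\mu$ is supported in $[-1,0]$. Hence
$$\re\int u\,d\mu=\re\int(1+u)\,d\mu-\re\psi(e)\leq\kappa(\psi).\qedhere$$
\end{proof}

\begin{theorem}\label{thm.descent} Suppose that every state in $\Sigma_\gamma(V)$, for $\gamma<\beta$, has a gapped GNS representation. Let $\varphi\in\Sigma_\beta(V)$ have GNS representation $(\pi,\xi)$. If $\|\pi(g_i)\xi-\xi\|<\delta<1$ for $i=1,\dots,4$, then
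$$\|(1-P_o)\xi\|^2\leq68\sqrt\delta.$$
\end{theorem}

\begin{proof} Let $\psi_n\in\cM_\beta(V)$ be an almost positive sequence converging to $\varphi$. Its restrictions to $C^*(S_X)$ have norm and value at $1$ both tending to $1$. They are therefore within $o(1)$ in norm of states $\rho_n$. By Lemma \ref{lm.states}(1), Proposition \ref{pn.filter} applies to $\rho_n$ for large $n$.

Suppose first that $\beta=0$. If $0\leq R\leq1$, the Fourier coefficients of $R$ have $\ell^2$-norm at most $\|\Phi(R)\|^{1/2}$. As $\psi_n$ is finitely supported, $\psi_n(R)\to0$ when $\|\Phi(R)\|\to0$. Proposition \ref{pn.filter} then forces $34\sqrt\delta\geq1$, and there is nothing to prove.

Now let $\beta\geq1$, so that $\psi_n\in\cM_{\gamma_n+1}(V)$ for some $\gamma_n<\beta$. Let $b=b^*\in\CC V$ have spectrum in $(0,1)$ in $C^*(V)$. Suppose that $b\leq3\varepsilon/4$ in all gapped representations, where $\varepsilon>0$. Let $a=(b-\varepsilon)/\|b-\varepsilon\|_1$. By hypothesis, $a$ is negative on $\Sigma_{\gamma_n}(V)$. Lemmas \ref{lm.witness} and \ref{lm.moments}, together with Proposition \ref{pn.filter}, provide positive contractions $R=R_n\in\CC S_X$ with
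$$\re\psi_n\big(R(b_o-\varepsilon)R\big)\leq o(1),\qquad\rho_n(1-R)\leq34\sqrt\delta.$$
Here and below, $o(1)$ refers to $n\to\infty$. Lemma \ref{lm.positive}, applied to $b$ and to $1-b$, gives
\begin{gather*}
\re\psi_n\big((2R-1)b_o(2R-1)\big)\geq-o(1),\\
\re\psi_n\big((1-R)b_o(1-R)\big)\leq\rho_n\big((1-R)^2\big)+o(1).
\end{gather*}
Combining these estimates with the identity
$$b_o=2Rb_oR+2(1-R)b_o(1-R)-(2R-1)b_o(2R-1),$$
we obtain $\varphi(b_o)\leq2\varepsilon+68\sqrt\delta$.

Let $J\subseteq C^*(V)$ be the common kernel of the gapped representations, and let $u\in J$ be a positive contraction. For small $\varepsilon$, we may take $b$ within $\varepsilon/4$ of $(1-\varepsilon)u+\varepsilon/2$. Letting $\varepsilon\to0$ gives $\varphi(u_o)\leq68\sqrt\delta$. A representation is gapped exactly when it kills $J$. Thus, as $u$ runs through an approximate unit of $J$, the operators $\pi(u_o)$ converge strongly to $1-P_o$. The theorem follows.
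\end{proof}

\section{The Main Theorem}\label{sec.main}

Theorem \ref{thm.descent} only says that a vector is close to the gapped part of a smaller copy of $V$. An error at each step would be fatal to a transfinite induction. For the states of Corollary \ref{cor.special}, the error can be removed by a contraction argument.

\begin{theorem}\label{thm.gapped} For every countable ordinal $\beta$, every state in $\Sigma_\beta(V)$ has a gapped GNS representation.
\end{theorem}

\begin{proof} Suppose $\beta$ is the least ordinal for which this fails. By Corollary \ref{cor.special} and Lemma \ref{lm.states}(2), there is a state $\varphi\in\Sigma_\beta(V)$ whose GNS vector $\xi$ is symmetric in $x_1,x_2,\dots$, with $\varphi(\ell)>1-t_0$ and $\varphi(\nu)=0$.

\textbf{Step 1: passing to infinitely many charts.} Let $G$ be the union of the groups $V_{x_1\cup\dots\cup x_n}$, and let $\cH_0$ be the closed span of $G\xi$. From now on, all operators act on $\cH_0$, and each chart is contained in a finite union of the $x_i$.

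The vectors symmetric in $\{x_i:i\geq m\}$ for some $m$ are dense in $\cH_0$. On such a vector, the projections $p_z$ attached to $Y=\{x_m,\dots,x_{m+n}\}$ converge as $n\to\infty$, because they decrease. The limit is also the weak limit of $(z\ x_i)$ as $i\to\infty$, so it does not depend on $m$. We again denote it by $p_z$, and define $L_x,U_x$ as before. Lemma \ref{lm.calculus} and \eqref{eq.half} now hold with no error terms, and $p_{x_i}\xi=\xi$.

Between the vectors just described, the coefficients of $L_{x_i}$ are eventually independent of $i$. Hence $L_{x_i}$ converges weakly to a positive contraction $\lambda$. This operator commutes with $G$, and so with every $p_z$. The same holds for the weak limit of $U_{x_i}^*U_{x_i}$. The latter limit has expectation $\varphi(\nu)=0$ in the cyclic vector $\xi$, so it vanishes. Exchanging $x$ with $x_i$ for large $i$, we find that for every chart $x$,
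\begin{equation}\label{eq.exact}
p_xL_xp_x=\lambda p_x,\qquad U_xp_x=0.
\end{equation}

Since $\ip{\lambda\xi}{\xi}>1-t_0$, there is $t<t_0$ for which the spectral projection of $\lambda$ on $[1-t,1]$ does not kill $\xi$. Replace $\cH_0$ by the range of this projection, and $\xi$ by its normalized image. The new vector is still symmetric, and its state still lies in $\Sigma_\beta(V)$ by Lemma \ref{lm.states}(2). We now have $\lambda\geq1-t$.

\textbf{Step 2: applying the descent theorem.} By \eqref{eq.exact}, $\|\xi-L_{x_i}\xi\|\leq\sqrt t$. For $i\neq j$, the transpositions $(x_i0\ x_j)$ and $(x_i1\ x_j)$ fix $L_{x_i}\xi$, so they move $\xi$ by at most $2\sqrt t$. Take $o=x_3$ in Section \ref{sec.descent}. Then
$$g_1=(x_10\ x_3)(x_30\ x_2)(x_10\ x_3),\qquad g_2=(x_10\ x_3)(x_31\ x_2)(x_10\ x_3).$$
Thus each $g_i$ moves $\xi$ by less than $6\cdot10^{-10}$. Theorem \ref{thm.descent} gives
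\begin{equation}\label{eq.close}
\|\xi-P_o\xi\|\leq1/20.
\end{equation}

\textbf{Step 3: a contraction.} For a chart $x$, put $A_x=\lambda^{-1/2}p_{x1}s_x$. Then
$$p_{x0}A_x=\lambda^{-1/2}L_x,\qquad(1-p_{x0})A_x=\lambda^{-1/2}U_x.$$
By \eqref{eq.exact}, $A_x$ maps the range of $p_x$ isometrically into the range of $p_{x0}$. Also $\|A_x\|\leq1.01$, and $\|(1-p_{x0})A_x\|\leq3/4$ by \eqref{eq.half}. It follows that
$$A_x^{(j)}=A_{x0^{j-1}}\cdots A_{x0}A_x$$
is isometric on the range of $p_x$ and satisfies
\begin{equation}\label{eq.contract}
\|(1-p_{x0^j})A_x^{(j)}\|\leq(3/4)^j,\qquad\|A_x^{(j)}\|\leq2+1.01\sum_{i\geq0}(3/4)^i\leq7.
\end{equation}
It commutes with $p_z$ and $A_z^{(j)}$ whenever $z$ is disjoint from $x$.

Let $\Omega$ be a finite union of charts disjoint from $x$, possibly empty. The operator $s_x$ commutes with $P_{x\cup\Omega}$, and $P_{x\cup\Omega}\leq P_{x0\cup\Omega}$. The latter projection commutes with $p_{x1}$ and $\lambda$. Iterating this observation,
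\begin{equation}\label{eq.keep}
A_x^{(j)}\text{ maps the range of }P_{x\cup\Omega}\text{ into the range of }P_{x0^j\cup\Omega}.
\end{equation}

\textbf{Step 4: building a gapped symmetric vector.} We claim that, for all $k\geq1$ and $\varepsilon>0$, there are disjoint charts $z_1,\dots,z_k$ and a unit vector $\eta$ with
$$P_{z_1\cup\dots\cup z_k}\eta=\eta,\qquad\|\eta-p_{z_1}\cdots p_{z_k}\eta\|\leq\varepsilon.$$

For $k=1$, consider $A_o^{(j)}P_o\xi$. By \eqref{eq.close} and \eqref{eq.contract}, its norm is at least $1-7/20$. After normalization, it has the required properties for $z_1=o0^j$ and large $j$, by \eqref{eq.contract} and \eqref{eq.keep}.

Suppose $\eta$ works for $k$ and a small $\varepsilon$. Put $x=z_k$ and
$$\eta'=A_{x0}^{(j)}A_{x1}^{(j)}\eta.$$
By \eqref{eq.exact}, $\eta$ is within $\varepsilon+\sqrt t$ of the range of $p_{x0}p_{x1}$. The operator applied to $\eta$ is isometric on that range and has norm at most $49$. Hence $\|\eta'\|\geq1-50(\varepsilon+\sqrt t)\geq1/2$.

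Now replace $z_k$ by the two charts $x00^j$ and $x10^j$. By \eqref{eq.keep}, $\eta'$ lies in the gapped subspace for the union of the resulting $k+1$ charts. By \eqref{eq.contract}, it is within $49\varepsilon+14(3/4)^j$ of the common range of their projections. This proves the claim.

\textbf{Step 5: the contradiction.} Choose $k\geq3$ with $t<t_0-C_0k^{-1/4}$, and apply the claim with $k+1$ charts. Let $\Omega$ be their union, so that $z_1,\dots,z_k$ is a frame in $\Omega$. The vector $\eta_0=p_{z_1}\cdots p_{z_{k+1}}\eta$ is symmetric in this frame. By Lemma \ref{lm.calculus}(3) and \eqref{eq.exact},
$$\ip{D_k\eta_0}{\eta_0}=\ip{(1-\lambda)\eta_0}{\eta_0}\leq t\|\eta_0\|^2.$$
The symmetrization of $\eta$ over the frame lies in the range of $P_\Omega$ and is within $\varepsilon$ of $\eta_0$. For small $\varepsilon$, the representation of $V_\Omega$ on the range of $P_\Omega$ therefore has $E_k<t_0-C_0k^{-1/4}$. This is impossible, since that representation is gapped.
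\end{proof}

\begin{theorem}\label{thm.main} Thompson's group $V$ does not have the approximation property.
\end{theorem}

\begin{proof} Otherwise $1\in\Sigma_\beta(V)$ for some countable $\beta$, by Lemma \ref{lm.AP}. By Theorem \ref{thm.gapped}, the trivial representation would then be gapped, which it is not.
\end{proof}

\section{Applications}\label{sec.app}

The AP passes to subgroups. A discrete group has the AP if and only if its reduced $C^*$-algebra has the operator approximation property (OAP), and if and only if its von Neumann algebra has the weak$^*$ OAP \cite{HK}.

\begin{corollary}\label{cor.groups} If a discrete group $G$ contains $V$, then $G$ fails the AP, $C^*_r(G)$ fails the OAP, and the von Neumann algebra of $G$ fails the weak$^*$ OAP.
\end{corollary}

This covers the Brin--Thompson groups $nV$, for example. It also passes to Toeplitz algebras. For a submonoid $P$ of a group, let $C^*_\lambda(P)$ be the $C^*$-algebra generated by the isometries $W_p$ of left translation on $\ell^2(P)$.

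\begin{corollary}\label{cor.semigroup} Let $P$ be a submonoid of a group $G$ that contains $V$. Suppose that $gP\cap P$ is a nonempty principal right ideal of $P$ for every $g\in G$. Then $C^*_\lambda(P)$ fails the OAP.
\end{corollary}

\begin{proof} If $gP\cap P=pP$ and $q=g^{-1}p$, then the compression of $\lambda_g$ to $\ell^2(P)$ is $W_pW_q^*$. Thus compression is a unital completely positive map $C^*_r(G)\to C^*_\lambda(P)$.

The sets $Pp^{-1}$, for $p\in P$, form a directed family with union $G$. Transport $C^*_\lambda(P)$ to $\ell^2(Pp^{-1})\subseteq\ell^2(G)$ by right translation, and take the strong$^*$ limit along this family. This gives a $*$-homomorphism $C^*_\lambda(P)\to C^*_r(G)$ sending $W_p$ to $\lambda_p$. The composition of the two maps is the identity on $C^*_r(G)$. Hence the OAP for $C^*_\lambda(P)$ would imply the OAP for $C^*_r(G)$, contrary to Corollary \ref{cor.groups}.
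\end{proof}

\begin{example} Let $P=F^+\bowtie S_\infty$ be the Zappa--Sz\'ep product of Thompson's monoid and the finitary symmetric group, introduced by Brin \cite{Brin}. Its group of fractions $\widehat V$ contains $V$. Each $g\in\widehat V$ has a reduced forest diagram, and all its other diagrams arise from this one by splitting leaves. In other words, $gP\cap P$ is nonempty and principal. So $P$ is a right LCM semigroup of the kind considered in \cite{Li}, and $C^*_\lambda(P)$ fails the OAP.
\end{example}

\begin{remark} The symmetric groups inside $V$ are used in Sections \ref{sec.gapped}--\ref{sec.main} at every stage, and we have no substitute for them in $F$ or $T$. We do not know whether these two groups have the AP, or whether $C^*_\lambda(F^+)$ has the OAP.
\end{remark}

\end{document}
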